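\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{quest}[subsubsection]{Question}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}\nc{\BunBb}{\overline{\Bun}_B}\nc{\Dmod}{\on{D-mod}}
\nc{\QCoh}{\on{QCoh}}\nc{\IndCoh}{\on{IndCoh}}\nc{\LS}{\on{LS}}
\nc{\Whit}{\on{Whit}}\nc{\Eis}{\on{Eis}}\nc{\IC}{\on{IC}}\nc{\Av}{\on{Av}}
\nc{\Sym}{\on{Sym}}\nc{\Hom}{\on{Hom}}\nc{\Maps}{\on{Maps}}\nc{\ad}{\on{ad}}
\nc{\Conn}{\on{Conn}}\nc{\Vect}{\on{Vect}}\nc{\Gr}{\on{Gr}}
\nc{\oX}{X^\circ}\nc{\cG}{\check G}\nc{\cT}{\check T}\nc{\cP}{\check P}
\nc{\cg}{\check{\mathfrak g}}\nc{\ft}{\mathfrak t}\nc{\fu}{\mathfrak u}
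\nc{\bA}{\mathbf A}\nc{\bC}{\mathbf C}\nc{\sH}{\mathsf H}
\nc{\BA}{\mathbb A}\nc{\BL}{\mathbb L}\nc{\BQ}{\mathbb Q}\nc{\BZ}{\mathbb Z}
\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}\nc{\CH}{\mathcal H}
\nc{\CK}{\mathcal K}\nc{\CM}{\mathcal M}\nc{\CN}{\mathcal N}\nc{\CO}{\mathcal O}
\nc{\CV}{\mathcal V}\nc{\CW}{\mathcal W}\nc{\CY}{\mathcal Y}

\begin{document}

\title[The ramified de Rham Langlands conjecture]{A counterexample to the ramified de Rham geometric Langlands conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be a smooth complete curve of positive genus in characteristic $0$, let $x\in X$, and let $G\ne1$ be a simply connected semisimple group. The ramified de Rham geometric Langlands conjecture identifies the Whittaker category of D-modules on $\Bun_G$ with full level structure at $x$ with the category of quasi-coherent sheaves on the stack of local systems on $X-x$. We prove that no such equivalence is compatible with Hecke functors. We also prove that the spectral decomposition fails already for tame ramification: when the exponents at $x$ are allowed to vary, the Hecke action does not extend to quasi-coherent sheaves on any moduli space of local systems having these exponents. Both proofs examine sequences of objects whose direct sum equals their direct product.
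\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{The main results}

We work over an algebraically closed field $k$ of characteristic $0$. Fix a smooth complete connected curve $X$ of genus $g\ge1$ and a point $x\in X$, and put $\oX=X-x$. Let $G\neq 1$ be semisimple and simply connected, for instance $SL_n$. Its dual group $\cG$ is adjoint.

\sssec{}

Let $\Bun_G^{\infty x}$ classify $G$-bundles on $X$ trivialized on the formal disc at $x$. The loop group of $G$ acts on $\Dmod(\Bun_G^{\infty x})$. We write $\Whit$ for the resulting Whittaker category. Let $\LS$ be the stack of de Rham $\cG$-local systems on $\oX$, with no condition at $x$.

\medskip

The ramified global geometric Langlands conjecture, recorded in \cite[Conjecture 6.4]{Ga1}, predicts an equivalence
\begin{equation}\label{e:conj}
\Whit\simeq\QCoh(\LS).
\end{equation}
To be a Langlands correspondence, \eqref{e:conj} must take Hecke functors at points of $\oX$ to tensoring with tautological bundles.\footnote{This requirement is left implicit in \cite{Ga1}. The statement there asks for linearity over the stack of local systems on the punctured disc, which we do not use.} We need this only for the adjoint representation $\cg$. It gives a Hecke functor and a tautological local system
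$$\sH:\Whit\to\Whit\otimes\Dmod(\oX),\qquad \CE\in\QCoh(\LS)\otimes\Dmod(\oX).$$
Call a continuous functor $\BL:\Whit\to\QCoh(\LS)$ \emph{Hecke-compatible} if $(\BL\otimes\on{Id})\circ\sH\simeq\CE\otimes\BL(-)$. No coherence is required of this isomorphism.

\begin{thm}\label{t:A}
There is no Hecke-compatible equivalence \eqref{e:conj}. More generally, a conservative Hecke-compatible functor $\Whit\to\QCoh(\LS)$ cannot have a left adjoint.
\end{thm}

The naive unramified conjecture is false as well, and it is corrected by passing to ind-coherent sheaves with nilpotent singular support \cite{AG}. That remedy is not available here: $\LS$ is formally smooth, and $\QCoh(\LS)\simeq\IndCoh(\LS)$.

\sssec{}\label{sss:tame}

One could still hope to replace $\QCoh(\LS)$ by some other category living over the stack of local systems. Our second theorem is an obstruction to this, and it occurs at tame level.

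\medskip

Let $\Bun_G^N$ and $\Bun_G^B$ classify $G$-bundles with a reduction of the fiber at $x$ to $N$, resp.\ $B$. The first is a $T$-torsor over the second. Let
$$\bC:=\Dmod(\Bun_G^N)^{T,\on{weak}}$$
be the category of weakly $T$-equivariant D-modules. It is a module over $\QCoh(\ft^*)$, and its fiber at $\lambda\in\ft^*$ is the category of $\lambda$-twisted D-modules on $\Bun_G^B$. It also has a Hecke functor $\sH:\bC\to\bC\otimes\Dmod(\oX)$. Local-global compatibility says that $\lambda$ records the exponents of the Langlands parameter at $x$. This suggests the following definition.

\begin{defn}\label{d:tame}
Let $\CY$ be a prestack locally of finite type, with a map to $\LS\times\ft^*$. We call $\CY$ \emph{tame} if at each geometric point $(\sigma,\lambda)$ of $\CY$ the connection $\ad(\sigma)$ has a regular singularity at $x$, with exponents congruent modulo $\BZ$ to the numbers $\langle\lambda,\eta\rangle$. Here $\eta$ runs through the weights of $\cg$, counted with multiplicity.
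\end{defn}

One example is the stack of logarithmic connections with a flag at $x$ preserved by the residue. Another is the formal completion of $\LS\times\ft^*$ along the set of all pairs $(\sigma,\lambda)$ as in the definition.

\begin{thm}\label{t:B}
Let $\CY$ be tame. There is no action of $\QCoh(\CY)$ on $\bC$ that restricts to the given action of $\QCoh(\ft^*)$ and for which $\CE$ acts by a functor isomorphic to $\sH$.
\end{thm}

In particular, $\bC$ cannot be identified, compatibly with $\sH$ and with exponents, with $\QCoh(\CY)$, with $\IndCoh(\CY)$, or with a subcategory of the latter defined by singular support.

\ssec{Earlier work}

\sssec{}

Drinfeld and Gaitsgory proved that $\Dmod(\Bun_G)$ is compactly generated \cite{DG2}. They left open what happens with deeper level structures, singling out $\Bun_G^N$ as the first case \cite[Sect.~0.4.3]{DG2}. Nam proved compact generation for $\Bun_G^B$ \cite{Nam}. Kashyap recently showed that with principal or full level structure the category is not even dualizable \cite{Ka}. This alone does not contradict \eqref{e:conj}, since $\QCoh(\LS)$ is not known to be dualizable either. We do not use Kashyap's result.

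\sssec{}

In the unramified case, both the spectral action and the corrected equivalence are theorems; see \cite{GLC}. For tame ramification with \emph{fixed} exponents, the spectral action is constructed by F{\ae}rgeman \cite{Fa}, conditionally on a form of the Satake functor announced there. In the Betti setting it is due to Nadler and Yun \cite{NY}. Theorem~\ref{t:B} shows that the de Rham spectral actions for the individual exponents cannot be put into one algebraic family.

\ssec{The idea of the proofs}

\sssec{}

A sequence of objects is \emph{null} if its direct sum maps isomorphically to its direct product. Sheaves whose supports leave every quasi-compact open substack form such a sequence, an observation made in \cite[Corollary 2.3.3]{DG2}. So a category of sheaves remembers something about going to infinity in the underlying stack. We show that the automorphic and the spectral sides disagree about it.

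\sssec{}

Consider connections of rank $2$ on $\oX$, and their logarithmic extensions to $X$ with exponents $\pm n$, as $n\to\infty$.

\medskip

A generic local system $L\oplus L^{-1}$ has such extensions whose underlying bundles stay in a bounded family. We deduce that sheaves on $\LS$ supported at this point cannot go to infinity. But the Eisenstein series with this eigenvalue do go to infinity in $\Bun_G$. This gives Theorem~\ref{t:A}.

\medskip

For the trivial local system, every such extension is isomorphic to $\CO(nx)\oplus\CO(-nx)$, and these do go to infinity. A spectral action would then force certain sequences in $\bC$ to be null. An index computation shows that they are not. This gives Theorem~\ref{t:B}.

\ssec{Scope and an open question}

Both arguments involve infinitely many exponents at once. They say nothing against the conjectures with fixed exponents, the Betti conjecture, or the restricted conjecture \cite[Conjecture 3.4.4]{Ga2}. We do not treat genus $0$ or non-integral levels, and we do not prove a corrected statement.

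\begin{quest}
Can both sides of \eqref{e:conj} be renormalized at infinity, without changing them at fixed exponents, so that they become equivalent?
\end{quest}

\ssec{Organization of the paper}

Sect.~\ref{s:null} treats null sequences, and Sect.~\ref{s:Eis} recalls Eisenstein series. Theorem~\ref{t:A} is proved in Sects.~\ref{s:Whit}--\ref{s:log}. Theorem~\ref{t:B} is proved in Sects.~\ref{s:index}--\ref{s:action}, independently of Theorem~\ref{t:A}.

\ssec{Conventions and notation}

\sssec{}

For DG categories and sheaves on stacks we follow \cite{DG1,DG2}. Thus DG categories are cocomplete, and schemes are classical. We write $\Maps$ for the complex of maps and $\Hom$ for its $H^0$. The $\CO$-module underlying a D-module is taken in the left realization, so that the dualizing D-module $\omega$ has underlying module $\CO$. Since $G$ is simply connected, the critical twisting used in \cite{Ga1} is integral, and we omit it.

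\medskip

We use repeatedly that a quasi-coherent complex on a Noetherian scheme vanishes if all its derived fibers at geometric points do.

\sssec{}

Fix $T\subset B\subset G$, and let $N,N^-$ be the corresponding maximal unipotent subgroups. Roots of $G$ are denoted by $\alpha$ and simple roots by $\alpha_i$. Let $\rho$ and $\rho^\vee$ be the half-sums of the positive roots and coroots. Given a $T$-bundle, $L_\alpha$ is the line bundle attached to $\alpha$. Let $t$ be a coordinate at $x$.

\sssec{}

Let $\Conn$ be the ind-scheme $\cg\otimes\Gamma(\oX,\Omega)$, and let $\cG_{\on{out}}$ be the group ind-scheme of maps $\oX\to\cG$. Then $\LS=\Conn/\cG_{\on{out}}$, sheafified in the \'etale topology. This agrees with the definition in \cite{Ga1}, because $\Gr_{\cG}\to\Bun_{\cG}$ is an \'etale-locally trivial $\cG_{\on{out}}$-torsor \cite{DS}.

\section{Null sequences}\label{s:null}

\ssec{The definition}

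\begin{defn}
A sequence $(c_n)$ in a DG category $\mathbf D$ is \emph{null} if $\bigoplus c_n\to\prod c_n$ is an isomorphism.
\end{defn}

For any sequence $(c_n)$ and any $e\in\mathbf D$, put
$$Q_{\mathbf D}(e):=\on{Cone}\Bigl(\Maps\bigl(e,\textstyle\bigoplus c_n\bigr)\to\prod\Maps(e,c_n)\Bigr).$$
The sequence is null if and only if all these complexes vanish. They do not change when finitely many $c_n$ are omitted.

\ssec{Formal properties}

\begin{lem}\label{l:null}\hfill
\begin{enumerate}
\item[(a)] Null sequences are preserved by passing to direct summands, and by continuous functors that have a left adjoint.
\item[(b)] Let $\mathbf D=\lim\mathbf D_i$ be a limit along continuous functors, and let $e=(e_i)$. Then $Q_{\mathbf D}(e)\simeq\lim Q_{\mathbf D_i}(e_i)$. In particular, a sequence which is null in every $\mathbf D_i$ is null.
\item[(c)] If $e$ is compact, then $H^0(Q_{\mathbf D}(e))=\prod\Hom(e,c_n)/\bigoplus\Hom(e,c_n)$.
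\end{enumerate}
\end{lem}

\begin{proof}
A retract of an isomorphism is an isomorphism, and a functor as in (a) preserves both sums and products. For (b), sums in $\mathbf D$ are computed componentwise, and $\Maps_{\mathbf D}$ is the limit of the complexes $\Maps_{\mathbf D_i}$. Part (c) is clear.
\end{proof}

Say that a sequence of (possibly twisted) D-modules on an algebraic stack \emph{escapes} if almost all its terms vanish on any given quasi-compact open substack. By (b), such a sequence is null.

\section{Recollections on Eisenstein series}\label{s:Eis}

\ssec{Deep strata}\label{ss:deep}

For a dominant coweight $\theta$, let $\Bun_G^{(\le\theta)}$ be the quasi-compact open substack of bundles all of whose $B$-reductions have degree $\le\theta$. These substacks exhaust $\Bun_G$.

\medskip

Call a coweight $\mu$ \emph{deep} if $\langle\mu,\alpha_i\rangle\ge2g$ for all $i$. For such $\mu$, the map $\mathsf p:\Bun_B^\mu\to\Bun_G$ is an isomorphism onto a closed substack
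$$Z^\mu\subset\Bun_G^{(\le\mu)},$$
the Harder--Narasimhan stratum \cite[Theorem 7.4.3]{DG2}. At a point induced from a $T$-bundle of degree $\mu$, its normal space is $\bigoplus_{\alpha>0}H^1(X,L_\alpha^{-1})$.

\ssec{Drinfeld's compactification}

\sssec{}

Let $j:\Bun_B^\mu\hookrightarrow\BunBb^\mu$ be Drinfeld's compactification, with its proper map $\bar{\mathsf p}$ to $\Bun_G$. For each sum $\beta$ of positive coroots there is a finite map
$$\iota_\beta:X^\beta\times\BunBb^{\mu+\beta}\to\BunBb^\mu$$
over $\Bun_G$, where $X^\beta$ is a product of symmetric powers of $X$. The substacks $X^\beta\times\Bun_B^{\mu+\beta}$ stratify $\BunBb^\mu$.

\medskip

A $\cT$-local system $\sigma$ on $X$ gives a rank one local system on $\Bun_T$. Tensor its pullback to $\BunBb^\mu$ with $\IC$, and let $\Eis^\mu_\sigma$ be the direct image under $\bar{\mathsf p}$. Put $\Eis_\sigma=\bigoplus_\mu\Eis_\sigma^\mu$.

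\sssec{}\label{sss:support}

The stratification has two consequences. First, $\Eis^\mu_\sigma$ vanishes on $\Bun_G^{(\le\theta)}$ unless $\mu\le\theta$. Second, for deep $\mu$, its restriction to $\Bun_G^{(\le\mu)}$ is the direct image of a shifted rank one local system on $Z^\mu$.

\medskip

We need the following results of Braverman and Gaitsgory.

\begin{thm}\label{t:BG}\hfill
\begin{enumerate}
\item[(a)] $\Eis_\sigma$ is a Hecke eigensheaf whose eigenvalue is induced from $\sigma$. In particular, $\sH(\Eis_\sigma)\simeq\Eis_\sigma\boxtimes\ad(\sigma)$.
\item[(b)] The object $j_*(\IC_{\Bun_B^\mu})$ lies in the heart of the t-structure. It has an exhaustive increasing filtration, bounded below, whose quotients are direct sums of objects $(\iota_\beta)_*(\CK\boxtimes\IC)$ with $\CK$ holonomic on $X^\beta$.
\end{enumerate}
\end{thm}

Part (a) is \cite[Theorem 2.1.5]{BG1}. Part (b) is Verdier dual to the description of $j_!(\IC)$ in \cite[Sect.~4]{BG2}. Only the list of irreducible constituents is needed from there, since one can then take the weight filtration.

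\begin{lem}\label{l:Phi}
The object $\mathsf p_*(\omega_{\Bun_B^\mu})$ belongs to the cocomplete DG subcategory of $\Dmod(\Bun_G)$ generated by $\Eis_{\on{triv}}$.
\end{lem}

\begin{proof}
Apply the continuous functor $\bar{\mathsf p}_*$ to the filtration in Theorem~\ref{t:BG}(b). It takes $(\iota_\beta)_*(\CK\boxtimes\IC)$ to $\Gamma_{\on{dR}}(X^\beta,\CK)\otimes\Eis^{\mu+\beta}_{\on{triv}}$, and $\Eis^{\mu+\beta}_{\on{triv}}$ is a summand of $\Eis_{\on{triv}}$.
\end{proof}

\section{A null sequence in the Whittaker category}\label{s:Whit}

\ssec{Whittaker averaging}

We define $\Whit$ using $N^-(\!(t)\!)$. By Raskin's theorem \cite[Sect.~2]{Ra}, it can be described by finite level structures, as follows.

\medskip

There are compact open subgroups $I_r\subset G(\!(t)\!)$, $r\ge0$, equipped with additive characters. Here $I_0=G[[t]]$, and $I_1$ is the conjugate by $t^{\rho^\vee}$ of the preimage of $N^-$ in $G[[t]]$. Let $\Whit^{\le r}$ be the category of D-modules on the algebraic stack $\Bun_G^{\infty x}/I_r$, twisted by the character. Then
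$$\Whit\simeq\lim_r\Whit^{\le r}$$
along the $*$-averaging functors. These functors have left adjoints $\Whit^{\le r}\to\Whit^{\le r'}$ for $r\le r'$. Up to a shift, the left adjoints are again given by $*$-averaging, and they are fully faithful when $r\ge1$.

\medskip

Let $\Av:\Dmod(\Bun_G)=\Whit^{\le0}\to\Whit$ be the left adjoint of the projection. For $r\ge1$, its $r$-th component is therefore, up to a shift, twisted pull-push along the quasi-compact maps
\begin{equation}\label{e:corr}
\Bun_G\leftarrow\Bun_G^{\infty x}/(I_0\cap I_r)\to\Bun_G^{\infty x}/I_r.
\end{equation}
The functor $\Av$ commutes with $\sH$, since modifications of bundles at different points commute.

\ssec{Averaging Eisenstein series}

For an object $c$ of a DG category, put $c^{\on{per}}=\bigoplus_{i\in\BZ}c[i]$.

\begin{prop}\label{p:aut}
Let $\sigma$ be a $\cT$-local system on $X$. For $n\ge g$, put $c_n=\Av(\Eis_\sigma^{2n\rho^\vee})$. Then every $c_n$ is non-zero, and the sequence $(c_n^{\on{per}})$ is null.
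\end{prop}

\begin{proof}
By Sect.~\ref{sss:support}, the sequence $(\Eis_\sigma^{2n\rho^\vee})^{\on{per}}$ escapes. So does its transform along \eqref{e:corr}, for each $r$. Hence $(c_n^{\on{per}})$ is null by Lemma~\ref{l:null}(b).

\medskip

The coweight $\mu=2n\rho^\vee$ is deep. Choose a $T$-bundle of degree $\mu$, trivialized on the disc at $x$. We compute the $!$-fiber of the first component of $c_n$ at the induced point. Put
$$\Sigma=I_1/(I_0\cap I_1)=\on{Ad}_{t^{\rho^\vee}}(N^-[[t]])/N^-[[t]],$$
and let $a:\Sigma\to\Bun_G$ be the map that modifies our bundle at $x$. By base change, the fiber is a shift of the de Rham cohomology of $a^!(\Eis^\mu_\sigma)$ twisted by an exponential.

\medskip

The torus $T$ acts on $\Sigma$ by conjugation, and a suitable cocharacter contracts $\Sigma$ to the base point. Since $T$ also acts by automorphisms of the bundle, $T$-conjugate points have isomorphic images under $a$. Therefore $a$ lands in the open substack $\Bun_G^{(\le\mu)}$, and the closed subset $a^{-1}(Z^\mu)$ is connected.

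\medskip

At the base point, the differential of $a$ followed by the projection to the normal space of $Z^\mu$ is the sum over $\alpha>0$ of the boundary maps
$$H^0\bigl(X,L_\alpha^{-1}(\on{ht}(\alpha)x)/L_\alpha^{-1}\bigr)\to H^1(X,L_\alpha^{-1}).$$
These are injective, because $L_\alpha^{-1}(\on{ht}(\alpha)x)$ has negative degree. So the base point is isolated in $a^{-1}(Z^\mu)$, and hence is its only point. By Sect.~\ref{sss:support}, $a^!(\Eis_\sigma^\mu)$ is then a non-zero object supported at one point. Its twisted de Rham cohomology is non-zero.
\end{proof}

\section{Logarithmic connections and the proof of Theorem~\ref{t:A}}\label{s:log}

\ssec{The main result of this section}

Call a geometric point of $\LS$ \emph{toral} if it is induced from a $\cT$-local system that extends to $X$ and has differential Galois group $\cT$.

\begin{prop}\label{p:spec}
Let $\CF_n\in\QCoh(\LS)$ be non-zero objects whose fibers vanish at all non-toral geometric points. Then the sequence $(\CF_n^{\on{per}})$ is not null.
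\end{prop}

\sssec{Proof of Theorem~\ref{t:A}}

Choose a non-zero $\varpi\in H^0(X,\Omega)$. Choose $\xi\in\on{Lie}(\cT)$ on which no non-zero character of $\cT$ vanishes; this is possible because $\dim_\BQ k=\infty$. Let $\sigma=d+\xi\varpi$. A non-zero regular form on $X$ is not the logarithmic derivative of a rational function. So $\sigma$ has differential Galois group $\cT$, and this stays true over extensions of $k$.

\medskip

Suppose that $\BL$ is conservative, is Hecke-compatible, and has a left adjoint. Put $\CF=\BL(\Av(\Eis_\sigma))$. Theorem~\ref{t:BG}(a) gives $\CE\otimes\CF\simeq\CF\boxtimes\ad(\sigma)$. At a geometric point $\sigma'$ this becomes
$$\ad(\sigma')\otimes\CF_{\sigma'}\simeq\ad(\sigma)\otimes\CF_{\sigma'}.$$
If $\CF_{\sigma'}\ne0$, then $\ad(\sigma')$ is semisimple and has the same set of constituents as $\ad(\sigma)$. The two therefore generate the same Tannakian category. This category is equivalent to $\on{Rep}(\cT)$, and its objects extend to $X$. Since $\cg$ is a faithful representation, the Galois group of $\sigma'$ is a maximal torus. Thus $\sigma'$ is toral.

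\medskip

With $c_n$ as in Proposition~\ref{p:aut}, the objects $\CF_n=\BL(c_n)$ are non-zero summands of $\CF$. The sequence $(\CF_n^{\on{per}})$ is null by Lemma~\ref{l:null}(a). This contradicts Proposition~\ref{p:spec}. \qed

\medskip

It remains to prove Proposition~\ref{p:spec}.

\ssec{A stack of logarithmic connections}

\sssec{}

For a standard maximal parabolic $\cP\subset\cG$, let $\chi_{\cP}$ be the sum of the roots in its unipotent radical. Fix a regular dominant cocharacter $\nu$ of $\cT$ such that
\begin{equation}\label{e:generic}
\langle w\nu,\chi_{\cP}\rangle\ne0\quad\text{for all $\cP$ and all $w$ in the Weyl group.}
\end{equation}

Let $\CM$ classify triples $(E,\nabla,s)$. Here $E$ is a $\cG$-bundle on $X$, $\nabla$ is a connection with a logarithmic pole at $x$, and $s\in\BA^1$. We require $\on{Res}_x\nabla$ and $s\nu$ to have the same image in $\cg/\!/\cG$. This algebraic stack is affine and of finite type over $\Bun_{\cG}$. Restriction to $\oX$ gives $\pi:\CM\to\LS$.

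\medskip

Let $\Upsilon:\QCoh\to\IndCoh$ denote tensoring with the dualizing complex. It takes $*$-pullbacks to $!$-pullbacks, and it is conservative on classical algebraic stacks.

\begin{lem}\label{l:proper}
The functor $\Upsilon\circ\pi^*:\QCoh(\LS)\to\IndCoh(\CM)$ has a left adjoint.
\end{lem}

\begin{proof}
Each $\cG_{\on{out}}^{\,n}\times\Conn$ is a formally smooth ind-scheme, and is a countable union of schemes of finite type. On such an ind-scheme $\Upsilon$ is an equivalence \cite[Theorems 9.1.2 and 10.1.1]{GR}. Taking the limit over $n$, we see that it is an equivalence on $\LS$. So it suffices to treat $\pi^!:\IndCoh(\LS)\to\IndCoh(\CM)$.

\medskip

Put $\widetilde\CM=\CM\times_{\Bun_{\cG}}\Gr_{\cG}$, so that $\CM=\widetilde\CM/\cG_{\on{out}}$. The map $s\mapsto s\nu$ from $\BA^1$ to $\cg/\!/\cG$ is finite. Hence $\widetilde\CM$ is finite over a closed sub-ind-scheme of $\Conn\times\Gr_{\cG}$, and so is ind-proper over $\Conn$. Thus $!$-pullback along each map
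$$\cG_{\on{out}}^{\,n}\times\widetilde\CM\to\cG_{\on{out}}^{\,n}\times\Conn$$
has a left adjoint, the direct image. By base change \cite[Sect.~2]{GR}, these left adjoints commute with the simplicial $!$-pullbacks. They therefore define a left adjoint on the limits.
\end{proof}

\ssec{Reduction theory for $\CM$}

Choose a quasi-compact open substack of $\Bun_{\cG}$ containing every bundle whose Harder--Narasimhan coweight $\theta$ satisfies $\langle\theta,\alpha_i^\vee\rangle\le2g-1$ for all $i$. Let $\CM_0\subset\CM$ be its preimage. By the \emph{degree} of a reduction to $\cP$ we mean the degree of the line bundle attached to $\chi_{\cP}$.

\begin{lem}\label{l:red}
Let $(E,\nabla,s)$ be a geometric point of $\CM$.
\begin{enumerate}
\item[(a)] If it has a flat reduction to a proper parabolic at the generic point of $X$, then $s\in\BQ$.
\item[(b)] If it is not in $\CM_0$, then it has a flat reduction of positive degree to some $\cP$.
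\item[(c)] If its automorphism group is infinite, then $s\in\BQ$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may assume that the parabolic is some $\cP$. The reduction extends to $X$ and remains flat. By the residue theorem, its degree is $-s\langle w\nu,\chi_{\cP}\rangle$ for some $w$. Now use \eqref{e:generic}.

\smallskip

(b) Choose $i$ with $\langle\theta,\alpha_i^\vee\rangle>2g-1$, and let $\cP$ be the corresponding maximal parabolic. The Harder--Narasimhan reduction induces a reduction to $\cP$ of degree $\langle\theta,\chi_{\cP}\rangle>0$. The obstruction to its flatness is a section of $(\cg/\on{Lie}\cP)_E\otimes\Omega(x)$. In characteristic $0$ this bundle is filtered by semistable bundles of slope at most $2g-1-\langle\theta,\alpha_i^\vee\rangle<0$; cf.\ \cite[Sect.~10]{DG2}. So the obstruction vanishes.

\smallskip

(c) There is a non-zero flat section of $\ad(E)$, which gives a flat reduction to the centralizer of a non-zero element of $\cg$. Such a centralizer lies in a proper Levi subgroup if the element is not nilpotent, and in the Jacobson--Morozov parabolic if it is. Apply (a).
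\end{proof}

\sssec{}\label{sss:M1}

A constructible subset of $\BA^1$ whose geometric points are all rational numbers is finite. So, by (c), removing finitely many fibers of $s$ from $\CM_0$ leaves an open substack $\CM_1$ with finite automorphism groups. Similarly, by (a) and (b), \emph{every quasi-compact open $\CM'\subset\CM$ containing $\CM_1$ coincides with $\CM_1$ away from finitely many fibers of $s$.}

\begin{lem}\label{l:generator}
The category $\IndCoh(\CM_1)$ has a single compact generator.
\end{lem}

\begin{proof}
Coherent complexes are compact \cite{DG1}. We find a coherent generator on each closed substack of $\CM_1$, by Noetherian induction. Since $!$-restriction to the reduced substack is conservative, we may assume that the substack is reduced. It then has a dense smooth open part. On this part $\IndCoh=\QCoh$ is generated by one perfect complex, because the diagonal is quasi-finite and separated \cite[Theorem A]{HR}. Extend this complex coherently, and add the direct image of a generator on the complement. An object right orthogonal to the sum has zero $!$-restriction to the complement. It is then a $*$-extension from the open part, where it vanishes too.
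\end{proof}

\begin{lem}\label{l:lattice}
Let $\sigma'$ be toral and let $n\ge1$ be an integer. Then $\sigma'$ lifts to a point of $\CM_0$ with $s=n$.
\end{lem}

\begin{proof}
View $\sigma'$ as a $\cT$-local system on $X$, and choose a flat trivialization on the disc at $x$. Modify the induced $\cG$-bundle at $x$ by $h\,t^{n\nu}$, with $h\in\cG$ general. The new connection has residue $n\nu$, so we get a point $(E,\nabla,n)$ of $\CM$. By Lemma~\ref{l:red}(b), it is enough to show that all its flat reductions to any $\cP$ have negative degree.

\medskip

Let $R$ be the irreducible representation with highest weight $\chi_{\cP}$. The Galois group of $\sigma'$ is $\cT$, so flat reductions correspond to $\cT$-fixed points of $\cG/\cP\subset\mathbb P(R)$. These are the finitely many lines spanned by extremal weight vectors $v$. The degree of the reduction is that of the line subbundle of $R_E$ determined by $v$. Before the modification this degree is $0$. After it, the degree is $-b$, where $b$ is the least integer with $t^bv\in h\,t^{n\nu}R[[t]]$. For general $h$, each $h^{-1}v$ has a non-zero component of highest weight. Hence $b=n\langle\nu,\chi_{\cP}\rangle>0$.
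\end{proof}

\ssec{Proof of Proposition~\ref{p:spec}}

Suppose that $(\CF_n^{\on{per}})$ is null. By Lemma~\ref{l:proper}, so is the sequence $\Upsilon\pi^*(\CF_n^{\on{per}})$ in $\IndCoh(\CM)$.

\medskip

By Lemma~\ref{l:red}(a), the fibers of $\pi^*\CF_n$ vanish where $s\notin\BQ$. Hence $\pi^*\CF_n\otimes_{k[s]}k(s)=0$. So $\pi^*\CF_n$ is the direct sum of its local cohomologies along the closed fibers of $s$. Let $\CG_n$ be the summand of $\Upsilon\pi^*(\CF_n^{\on{per}})$ supported over $s=n$. The sequence $(\CG_n)$ is null, and $\CG_n\simeq\CG_n[1]$.

\medskip

Each $\CF_n$ has a non-zero fiber at some toral point. So Lemma~\ref{l:lattice} gives $\CG_n|_{\CM_1}\ne0$ for $n\gg0$. Let $e$ be a compact generator of $\IndCoh(\CM_1)$. Then $\Hom(e,\CG_n|_{\CM_1})\neq0$ for $n\gg0$, and Lemma~\ref{l:null}(c) gives $Q_{\IndCoh(\CM_1)}(e)\ne0$.

\medskip

Let $\tilde e$ be the $*$-extension of $e$ to $\CM$. Let $\CM'\supset\CM_1$ be quasi-compact and open. By Sect.~\ref{sss:M1}, for almost all $n$ the object $\CG_n|_{\CM'}$ is the $*$-extension of $\CG_n|_{\CM_1}$. The functor of $*$-extension is continuous, and finitely many terms do not affect $Q$. So restriction is an isomorphism
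$$Q_{\IndCoh(\CM')}(\tilde e|_{\CM'})\to Q_{\IndCoh(\CM_1)}(e).$$
By Lemma~\ref{l:null}(b), $Q_{\IndCoh(\CM)}(\tilde e)\neq0$. Thus $(\CG_n)$ is not null, a contradiction. \qed

\section{An index computation}\label{s:index}

\ssec{The statement}

From now on fix a deep coweight $\mu$, and put $Z=Z^\mu$ and $U_0=\Bun_G^{(\le\mu)}$. Let $W_m$ be the irreducible representation of $G$ with highest weight $\lambda_m:=2m\rho$; it is self-dual. Let $\CW_m$ be the vector bundle on $\Bun_G$ associated with $W_m$ and the fiber of the universal bundle at $x$.

\begin{prop}\label{p:index}
For $m\gg0$, the local cohomology $R\Gamma_Z(U_0,\CW_m)$ is non-zero.
\end{prop}

We compute the Euler characteristic by the method of Teleman and Woodward \cite{TW}.

\ssec{Proof of Proposition~\ref{p:index}}

\sssec{}

Let $\CN$ be the normal bundle of $Z$. The local cohomology has an exhaustive increasing filtration with quotients
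\begin{equation}\label{e:graded}
R\Gamma(Z,\CW_m\otimes\det\CN\otimes\Sym^n\CN)[-\on{rk}\CN],\qquad n\ge0.
\end{equation}

Rigidifying $T$-bundles at $x$ gives $\Bun_T^\mu\simeq A\times BT$, where $A$ is a product of components of the Picard variety. For $\alpha>0$ we have $H^1(X,L_\alpha)=0$. So $Z\to\Bun_T^\mu$ is the classifying stack of a unipotent group scheme; cf.\ \cite[Proposition 11.1.4]{DG2}. The Lie algebra of this group scheme and the restriction of $\CN$ to $\Bun_T^\mu$ are
$$\fu=\bigoplus_{\alpha>0}\fu_\alpha,\quad\fu_\alpha=H^0(X,L_\alpha);\qquad\bigoplus_{\alpha>0}\CN_\alpha,\quad\CN_\alpha=H^1(X,L_\alpha^{-1}).$$
The restriction of $\CW_m$ is $\CO_A\boxtimes W_m$.

\medskip

To compute \eqref{e:graded}, one takes the Chevalley complex of $\fu$, then $T$-invariants, and then $R\Gamma(A,-)$. Both $\fu_\alpha^\vee$ and $\CN_\alpha$ have $T$-weight $-\alpha$. Hence \eqref{e:graded} is finite-dimensional, and it vanishes for $n\gg0$. Up to sign, the Euler characteristic of $R\Gamma_Z(U_0,\CW_m)$ is
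\begin{equation}\label{e:chi}
\chi\Bigl(A,\Bigl[W_m\cdot\det\CN\cdot\prod_{\alpha>0}\Sym(\CN_\alpha)\,\Lambda_{-1}(\fu_\alpha^\vee)\Bigr]^T\Bigr),
\end{equation}
where $\Lambda_{-1}=\sum_i(-1)^i\Lambda^i$.

\sssec{}

Choose an effective canonical divisor $y_1+\dots+y_{2g-2}$. Serre duality gives $\CN_\alpha=H^0(X,L_\alpha\otimes\Omega)^\vee$. So in equivariant K-theory
$$[\CN_\alpha]=[\fu_\alpha^\vee]+\sum_i[L_{\alpha,y_i}^{-1}],\qquad\Sym(\CN_\alpha)\,\Lambda_{-1}(\fu_\alpha^\vee)=\prod_i\Sym(L_{\alpha,y_i}^{-1}).$$
On $A$, the line bundle $L_{\alpha,y_i}$ is algebraically equivalent to $L_{\alpha,x}$, which is trivial. Put $\gamma=\sum_{\alpha>0}\on{rk}(\CN_\alpha)\,\alpha$, so that $\det\CN$ has weight $-\gamma$. By Riemann--Roch, \eqref{e:chi} equals $\chi(A,\det\CN)$ times the multiplicity of the weight $\gamma$ in
$$W_m\otimes\Sym(\on{Lie}N^-)^{\otimes(2g-2)}.$$

This multiplicity is positive for $m\gg0$. Indeed, $\gamma$ lies in the root lattice, so it is eventually a weight of $W_m$.

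\medskip

Finally, $\det\CN_\alpha=(\det R\Gamma(X,L_\alpha^{-1}))^{-1}$ is the pullback of a theta bundle along the map $A\to\on{Pic}(X)$ given by $-\alpha$. As $G$ is semisimple, the product of these maps over $\alpha>0$ is finite. So $\det\CN$ is ample on $A$, and $\chi(A,\det\CN)>0$. \qed

\section{Proof of Theorem~\ref{t:B}}\label{s:action}

Let $\CY$ be tame and put $\bA=\QCoh(\CY)$. Assume that $\bA$ acts on $\bC$ as in the theorem, and denote the action by $\star$. A \emph{test scheme} is an affine scheme $S$ of finite type with a map to $\CY$.

\ssec{The locus of trivial local systems}

\sssec{}\label{sss:spread}

Every test scheme has a finite partition into integral locally closed subschemes $S_i$, with finite \'etale covers $S_i'\to S_i$, such that the following holds. The pullback of $\CE$ to $\oX\times S'_i$ extends to a vector bundle $\bar\CE$ on $X\times S'_i$ with a logarithmic connection along $X$, whose residue has characteristic polynomial
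$$\prod_\eta\bigl(z-\langle\lambda,\eta\rangle-n_\eta\bigr).$$
Here the $n_\eta$ are integers, constant on $S_i'$.

\medskip

Indeed, at a geometric generic point such an extension exists by Definition~\ref{d:tame}. Spread it out and use Noetherian induction.

\medskip

Let $S(m)\subset S$ be the set of points where $\lambda=\lambda_m$ and $\ad(\sigma)$ is geometrically trivial.

\begin{lem}\label{l:finite}
For each test scheme $S$, the set $S(m)$ is empty for almost all $m$.
\end{lem}

\begin{proof}
A logarithmic lattice in a trivial connection is stable under $t\partial_t$. So it has a basis $t^{a_l}v_l$, where the $v_l$ form a basis of flat sections and the $a_l$ are the eigenvalues of the residue. Thus at a geometric point of $S_i'$ lying over $S(m)$ we have
$$\bar\CE\simeq\bigoplus_\eta\CO\bigl(-(\langle\lambda_m,\eta\rangle+n_\eta)x\bigr).$$
The dimension of $H^0$ of this bundle tends to infinity with $m$. But $\dim H^0(X,\bar\CE)$ is bounded on $S'_i$.
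\end{proof}

\sssec{}

Next we find equations for this locus. Fix $y\in\oX$. For a D-module $M$ on the affine curve $\oX$, put
$$\mathsf h(M)=\on{Cone}\bigl(\nabla:\Gamma(\oX,M(-y))\to\Gamma(\oX,M\otimes\Omega)\bigr).$$
Let $M_y$ be the derived fiber of the underlying $\CO$-module. The complex $\mathsf h(M)$ is the cone of the evaluation map from the de Rham complex of $M$ to $M_y$. So we have a map $\delta:M_y\to\mathsf h(M)$ of continuous functors $\Dmod(\oX)\to\Vect$.

\medskip

If $M$ is a local system, then $\mathsf h(M)$ lies in degree $0$, and $\ker\delta$ consists of the values of flat sections. In this case \emph{$\delta=0$ if and only if $M$ is trivial}.

\medskip

Apply this to $\CE\in\bA\otimes\Dmod(\oX)$. We obtain $\CH:=\mathsf h(\CE)\in\bA$ and $\delta:\CE_y\to\CH$. Equivalently, we obtain a map
$$\varphi:\CO_\CY\to\CV:=\CE_y^\vee\otimes\CH.$$
Let $\CY_m$ be the formal completion of $\CY$ along $\lambda=\lambda_m$.

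\begin{lem}\label{l:bundle}
On $\CY_m$, the object $\CH$ is a vector bundle of rank $d=2g\dim G$.
\end{lem}

\begin{proof}
Let $S=\on{Spec}R$ be a test scheme mapping to $\CY_m$. On $S$, the object $\CH$ is the cone of a map of flat $R$-modules that is injective on all fibers. Such a map remains injective after tensoring with any $R/\mathfrak p$, and hence with any module. So $\CH$ is a flat module.

\medskip

On $S_i'$, the eigenvalues of the residue are constant. So for $l\gg0$ the pullback of $\CH$ to $S'_i$ is
$$\on{Cone}\bigl(R\Gamma(X,\bar\CE(lx-y))\to R\Gamma(X,\bar\CE(lx)\otimes\Omega(x))\bigr).$$
This complex is perfect, and has rank $d$ by Riemann--Roch. Hence $\CH|_{S_i}$ is a vector bundle of rank $d$.

\medskip

Given a point of $S$, choose $u:R^d\to\CH$ that is an isomorphism on the fiber there. The set of points where $u$ is an isomorphism on fibers is open in each $S_i$, so it is constructible. It is also stable under generization. Indeed, in a flat module over a local ring, elements that are independent modulo the maximal ideal are independent; apply this over each quotient of the local ring by a prime. So the set is open. On it the cone of $u$ has zero fibers, and so vanishes.
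\end{proof}

\sssec{}\label{sss:K}

Let $\bA_m\subset\bA$ and $\bC_m\subset\bC$ be the full subcategories of objects supported set-theoretically over $\lambda_m\in\ft^*$. Restriction identifies $\bA_m$ with $\QCoh(\CY_m)$, compatibly with tensor products; this is \cite[Proposition 7.1.3]{GR} applied to every test scheme. So $\QCoh(\CY_m)$ acts unitally on $\bC_m$.

\medskip

By Lemma~\ref{l:bundle}, the pair $(\CV,\varphi)$ defines a map $f_m:\CY_m\to\BA^r/GL_r$, with $r=2g(\dim G)^2$. Let $I$ be the ideal of $0\in\BA^r$, and let $J_m$ be the ideal of $\lambda_m\in\ft^*$. Put
$$\CK_{m,n}=f_m^*\bigl((\CO/I^n)^\vee\bigr)\otimes(\CO_{\ft^*}/J_m^n)^\vee\in\bA_m\subset\bA,$$
where $\vee$ is the dual of a perfect complex.

\medskip

The restriction of $\CK_{m,n}$ to any test scheme $S$ is perfect. Indeed, among complexes on $S$ supported over $\lambda_m$, it is the tensor product of a dualizable object and a compact one. It is supported on $S(m)$. Moreover, $\on{colim}_n\CK_{m,n}$ is the pullback under $f_m$ of the local cohomology of $\CO$ at the origin.

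\begin{lem}\label{l:support}
Suppose that $M\in\bC_m$ satisfies $\sH(M)\simeq M\boxtimes\ad(\on{triv})$. Then the map
$$\on{colim}_n\,\CK_{m,n}\star M'\to M'$$
is an isomorphism for every $M'$ in the cocomplete DG subcategory generated by $M$.
\end{lem}

\begin{proof}
Let $\QCoh(\BA^r/GL_r)$ act on $\bC_m$ through $f_m^*$. Let $\mathcal R$ be the direct image of $\CO$ from the complement of the origin. The cone of our map is $\mathcal R\star M'$, so it suffices to prove $\mathcal R\star M=0$.

\medskip

We have $\CE\star M\simeq M\boxtimes\ad(\on{triv})$. Since $\delta$ vanishes on a trivial local system, $\delta\star M=0$, and hence $\varphi\star M=0$. Let $\partial:\mathcal J\to\CO$ be the fiber of the universal section $\varphi$ on $\BA^r/GL_r$. Then $\partial\star M$ has a section. By iteration, so does $\partial^{\otimes r}\star M$.

\medskip

Away from the origin, $\mathcal J=\mathcal Q[-1]$ for a vector bundle $\mathcal Q$ of rank $r-1$. The map $\partial^{\otimes r}$ is invariant under the symmetric group, so there it factors through $\Lambda^r(\mathcal Q)[-r]=0$. Thus $\mathcal R\otimes\partial^{\otimes r}=0$. We conclude that a zero map to $\mathcal R\star M$ has a section. So $\mathcal R\star M=0$.
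\end{proof}

\ssec{Null sequences forced by the action}

\begin{lem}\label{l:forced}
For any objects $\CG_m\in\bC_m$ and any integers $n(m)\ge1$, the sequence $(\CK_{m,n(m)}\star\CG_m)$ is null in $\bC$.
\end{lem}

\begin{proof}
Write $\CK_m=\CK_{m,n(m)}$ and $\CK=\bigoplus_m\CK_m$. By Sect.~\ref{sss:K} and Lemma~\ref{l:finite}, $\CK$ is perfect on every test scheme. So $\CK$ and all the $\CK_m$ are dualizable in $\bA$, and they act on $\bC$ by functors that preserve products.

\medskip

Let $u:\bigoplus\CG_m\to\prod\CG_m$ be the canonical map. We have $\CK_l\star\CG_m=0$ for $l\ne m$. So $\CK_l\star u$ is an isomorphism for every $l$, and hence so is $\CK\star u$. But $\CK\star u$ is the canonical map $\bigoplus\CK_m\star\CG_m\to\prod\CK_m\star\CG_m$.
\end{proof}

\ssec{A sequence that is not null}

\sssec{}

Choose an exhaustion $U_0\subset U_1\subset\cdots$ of $\Bun_G$ by quasi-compact open substacks, with $U_0$ as in Sect.~\ref{s:index}. Then $\bC=\lim_l\bC(U_l)$, where $\bC(U_l)$ is defined using the preimage of $U_l$ in $\Bun_G^N$.

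\medskip

An object of $\bC$ has an underlying quasi-coherent complex on $\Bun_G^B$. Let $\Gamma_l$ denote its derived sections over the preimage of $U_l$. This functor is continuous, because the preimage is quasi-compact and has affine stabilizers \cite{DG1}. Let $\mathcal D\in\bC$ be the D-module induced from the structure sheaf of $\Bun_G^N$, with its weak $T$-equivariance. For every $l$, its restriction to $\bC(U_l)$ corepresents $\Gamma_l$, and so is compact.

\sssec{}

For $\CF\in\Dmod(\Bun_G)$, let $\CF(\lambda_m)\in\bC$ be its pullback to $\Bun_G^N$, with the equivariance twisted by the character $\lambda_m$. We fix signs so that the corresponding line bundle on $\Bun_G^B$ is ample along the fibers over $\Bun_G$, and so that $\CF(\lambda_m)\in\bC_m$. (Definition~\ref{d:tame} does not depend on the sign of $\lambda$.) The functor $\CF\mapsto\CF(\lambda_m)$ is continuous and commutes with $\sH$.

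\medskip

Put $\Phi=\mathsf p_*(\omega_{\Bun_B^\mu})$ and $\CG_m=\Phi(\lambda_m)$. The object $\Phi$ is a $*$-extension from $U_0$. On $U_0$, its underlying $\CO$-module is the local cohomology of $\CO$ along $Z$. By the Borel--Weil theorem,
$$\Gamma_l(\CG_m)\simeq\Gamma_0(\CG_m)\simeq R\Gamma_Z(U_0,\CW_m)\qquad\text{for all }l.$$
By Proposition~\ref{p:index}, this is non-zero for $m\gg0$; we discard the other $m$. After shifting $\CG_m$, we can therefore choose a class in $H^0(\Gamma_m(\CG_m))$ whose restriction to $U_0$ is non-zero.

\sssec{}

By Theorem~\ref{t:BG}(a) and Lemma~\ref{l:Phi}, we may apply Lemma~\ref{l:support} to $M=\Eis_{\on{triv}}(\lambda_m)$ and $M'=\CG_m$. This gives
$$\CG_m\simeq\on{colim}_n\,\CK_{m,n}\star\CG_m.$$
Since $\Gamma_m$ is continuous, for some $n(m)$ the chosen class lifts to a class
$$b_m\in H^0(\Gamma_m(\CF_m)),\qquad\CF_m:=\CK_{m,n(m)}\star\CG_m.$$
The restriction of $b_m$ to $U_0$ is non-zero.

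\medskip

Form the complexes $Q$ for the sequence $(\CF_m)$. For each $l$, the restrictions to $U_l$ of the classes $b_m$ with $m\ge l$ define an element of
$$H^0\bigl(Q_{\bC(U_l)}(\mathcal D)\bigr)=\prod_mH^0(\Gamma_l(\CF_m))\Big/\bigoplus_mH^0(\Gamma_l(\CF_m)).$$
These elements are compatible as $l$ varies, and the one for $l=0$ is non-zero. By Lemma~\ref{l:null}(b) and the Milnor exact sequence, $H^0(Q_\bC(\mathcal D))$ surjects onto the inverse limit of these groups. Hence $Q_\bC(\mathcal D)\ne0$, and $(\CF_m)$ is not null.

\medskip

This contradicts Lemma~\ref{l:forced}, and Theorem~\ref{t:B} is proved. \qed

\end{document}
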